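\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathsf P}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\bga}{\boldsymbol\gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Entropic chaos on the diffusive scale]{Entropic Chaos on the Diffusive Scale:\\ from a Kac Gas to the Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

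\begin{abstract}
We consider $N$ particles on the torus of dimension $d=2$ or $3$ that move freely and undergo random elastic collisions with their neighbors. Let $\ep$ be the mean free path. On the diffusive time scale, where each particle collides about $\ep^{-2}$ times, we prove that the $N$-particle law stays within relative entropy $o(N\ep^2)$ of a product of local Maxwellians whose velocity solves the \emph{incompressible Navier--Stokes equations}, with an explicit viscosity. The estimate is quantitative and holds as long as the solution is smooth. In two dimensions it is uniform in time. The number of particles in an interaction volume only has to exceed a power of $\log(1/\ep)$, so $\ep$ may be as small as $N^{-1/d}$ up to logarithms. The model has no velocity or density cutoff. The main tool is a \emph{multiscale second-order estimate}, which combines concentration with entropy dissipation.
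\end{abstract}
\maketitle

\section{Introduction}

Mean-field jump processes were introduced by Kac \cite{Kac} as a way to pass from colliding molecules to the equations of a gas. The step from particles to a kinetic equation is propagation of chaos, and relative entropy has become one of the main tools for quantifying it. Following the work of Jabin and Wang \cite{JW} on diffusions and of Lim, Lu and Nolen \cite{LLN} on bimolecular reactions, Lim and Zhang \cite{LZ} proved an entropic estimate for \emph{mixed mean-field jump processes}. In these processes an independent motion is superposed with jumps that depend on the empirical measure. Sharper estimates for marginals of diffusions are given in \cite{Lacker,AL}. The estimate of \cite{LZ} concerns particles that all interact with each other, and its constant grows at least exponentially with the number of jumps per particle.

Fluid equations arise in the opposite situation, where the interaction is local and the number of jumps diverges. The basic example is the spatially inhomogeneous Kac process, with generator
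\begin{equation}\label{eq:gen}
\mathcal L_N=\frac1\ep\sum_{i=1}^Nv_i\cdot\nabla_{x_i}
+\frac1{\ep^2(N-1)}\sum_{i<j}a_r(x_i-x_j)(\sP_{ij}-1).
\end{equation}
Here $a_r$ is a probability density supported in the ball of radius $r\le\ep$, and $\sP_{ij}$ averages over the outcomes of an elastic collision of particles $i$ and $j$. This process has the mixed structure of \cite{LZ}, with the difference that particles jump in pairs, so that momentum and energy are conserved. Its mean-field parameter is
\[
n=Nr^d,
\]
the order of the number of particles in an interaction volume. Letting $N\to\infty$ first gives a mollified Boltzmann equation \cite{GM}. As $\ep\to0$, solutions of the Boltzmann equation with Mach number $\ep$ converge to solutions of the incompressible Navier--Stokes equations \cite{BGL,DEL,GSR}. The question addressed here is whether the particles themselves follow these equations when $N$ and $1/\ep$ grow together, with $n$ possibly much smaller than the number $\ep^{-2}$ of collisions per particle.

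Two kinds of results are known; see \cite{BGSS,PS} for recent discussions. The first kind passes through the kinetic equation. Lachowicz and Pulvirenti \cite{LP} obtained the compressible Euler equations in this way from a stochastic system like \eqref{eq:gen}. Deng, Hani and Ma \cite{DHM} obtained the Euler and Navier--Stokes--Fourier equations from deterministic hard spheres, which is a much harder dynamics. Their Navier--Stokes theorem requires a mean free path $\ep\gg(\log\log N)^{-1/4}$. The second kind is a direct hydrodynamic limit, in the tradition of \cite{Yau,OVY}. For the Navier--Stokes equations this was carried out by Esposito, Marra and Yau \cite{EMY}, Quastel and Yau \cite{QY}, and Beltr\'an and Landim \cite{BL}. Their models are lattice gases with finitely many velocities, in which particles move by random walks.

We prove a direct limit for \eqref{eq:gen}. Let $u$ be a smooth solution of the Navier--Stokes equations with the viscosity \eqref{eq:nu} below, and let $M_t$ be the Maxwellian with unit density, unit temperature and velocity $\ep u(t,x)$. For initial law $M_0^{\otimes N}$, the law $\brho_t$ of the particles satisfies
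\begin{equation}\label{eq:intro}
\frac{\cH(\brho_t\|M_t^{\otimes N})}{N\ep^2}\le C\log^2(1/\ep)\,\big(n^{-1/3}+\ep^2r^{-d/2}\big).
\end{equation}
The normalization is dictated by the flow itself, since $M_t^{\otimes N}$ has relative entropy of order $N\ep^2$ with respect to equilibrium. For $r=\ep$ the right side tends to zero as soon as $\ep\to0$ and $N\ep^d\gg\log^6(1/\ep)$. In dimension two this condition is necessary up to the logarithm. To our knowledge, this is the first derivation of the Navier--Stokes equations from a continuum gas with free flight and elastic collisions that allows a mean free path polynomially small in $N$.

The entropy method of \cite{JW,LLN,LZ} closes by means of a concentration inequality for a centered second-order statistic $\Xi$. Applied in each interaction volume, such an inequality can give at best
\[
|\E\,\Xi|\le C\,\cH(\brho_t\|M_t^{\otimes N})+CN/n.
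\]
The last term exceeds the signal $N\ep^2$ unless $n\gg\ep^{-2}$. We replace it by $o(N\ep^2)$, using the entropy dissipated by collisions. The dissipation makes the law nearly invariant under exchanges of nearby velocities, which allows one factor of $\Xi$ to be averaged over larger and larger cubes. This idea comes from the second-order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}, and from its use in relative entropy estimates by Jara and Menezes \cite{JM}, both for lattice systems. In a gas, collisions do not act on positions, and empty regions may block all exchanges. We therefore stop the averaging along a Whitney decomposition around such regions and apply concentration on the stopped cubes. The identification of the viscosity by a sharp lower bound on the dissipation follows the kinetic relative entropy method \cite{BGL,SR}.

The result has limits. It concerns smooth solutions, isotropic collisions with a rate independent of the velocities, and data whose density and temperature are constant to order $\ep$. We do not treat Leray solutions, the temperature equation, or bounded $n$.

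\medskip
\emph{Organization.} Section \ref{sec:main} states the assumptions and results. Section \ref{sec:apriori} contains the a priori estimates. The entropic estimate is proved in Section \ref{sec:proof}, using two factorization lemmas that are established in Section \ref{sec:fact}. Section \ref{sec:cases} discusses special regimes, and the appendix justifies the entropy dissipation inequality.

\section{Settings and Main Results}\label{sec:main}

\subsection{The particle system}
Let $d\in\{2,3\}$ and $\Pi=\T^d\times\R^d$, where $\T^d=\R^d/\mathbb Z^d$. Points of $\Pi$ are written $z=(x,v)$. The reference measures are
\[
\gamma(dz)=(2\pi)^{-d/2}e^{-|v|^2/2}\,dx\,dv,\qquad \bga=\gamma^{\otimes N}.
\]
We write $\cH$ for relative entropy, and $\cH_N=\cH/N$ for measures on $\Pi^N$. The parameters satisfy $N\ge2$ and $0<r\le\ep\le1/4$.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} (\emph{Local interaction}). We have $a_r=r^{-d}a(\cdot/r)$, where $a$ is a bounded radial probability density on $\R^d$. It is supported in $\{|\zeta|\le1\}$ and has a positive lower bound on $\{|\zeta|\le1/2\}$.
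\end{enumerate}

A collision of particles $i$ and $j$ replaces their velocities by
\[
\frac{v_i+v_j}2\pm\frac{|v_i-v_j|}2\,\omega,
\]
with $\omega$ uniform on the unit sphere. The operator $\sP_{ij}$ averages a function over $\omega$. It is a conditional expectation under $\bga$. Its version for functions of $(z,z_*)\in\Pi^2$ is denoted by $\sP$.

For fixed parameters the jump part of \eqref{eq:gen} is bounded. Hence $\mathcal L_N$ generates a Markov process, which preserves $\bga$, the kinetic energy and permutation invariance. Let $\brho_t$ be its law at time $t$, and let $f_t=d\brho_t/d\bga$.

\begin{enumerate}[label=(A\arabic*),start=2]
\item\label{A2} (\emph{Mach number of order $\ep$}). The law $\brho_0$ is permutation invariant, and $\log\int f_0^2\,d\bga\le C_0N\ep^2$.
\end{enumerate}

\subsection{The limit equation}
Let $(u,p)$ be a smooth solution of
\begin{equation}\label{eq:NS}
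\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad\nabla\cdot u=0,\qquad\int_{\T^d}p\,dx=0
\end{equation}
on $[0,T)\times\T^d$, where $0<T\le\infty$.

\begin{enumerate}[label=(A\arabic*),start=3]
\item\label{A3} (\emph{Regularity}). The function
\[
\Theta(t)=\|u(t)\|_{C^4}+\|\partial_tu(t)\|_{C^1}+\|p(t)\|_{C^1}+\|\partial_tp(t)\|_{\infty}
\]
satisfies $\sup_{t<T}\Theta(t)+\int_0^T\Theta(t)\,dt\le C_1$.
\end{enumerate}

The associated local Maxwellian is the probability measure
\[
M_t(dz)=(2\pi)^{-d/2}e^{-|v-\ep u(t,x)|^2/2}\,dx\,dv .
\]
The law $M_0^{\otimes N}$ satisfies \ref{A2} with $C_0=\|u(0)\|_\infty^2$. The viscosity of the particle system will turn out to be
\begin{equation}\label{eq:nu}
\nu_*=2+\nu_c,\qquad\nu_c=\frac{m_2}{4d}\,\frac{r^2}{\ep^2},\qquad m_2=\int|\zeta|^2a(\zeta)\,d\zeta .
\end{equation}
The first term is due to momentum carried in free flight. The second is due to momentum exchanged between colliding particles at different positions.

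\subsection{Entropic estimate and propagation of chaos}
Set
\[
n=Nr^d,\qquad\Lambda=\log(1/\ep),\qquad\delta=n^{-1/3}+\ep^2r^{-d/2},\qquad h(t)=\ep^{-2}\cH_N(\brho_t\|M_t^{\otimes N}).
\]

\begin{theorem}[Entropic estimate]\label{thm:main}
Assume \ref{A1}--\ref{A3}. There is a constant $C$, depending only on $a$, $C_0$ and $C_1$, such that
\[
\sup_{0\le t<T}h(t)\le C\big(h(0)+|\nu-\nu_*|+\Lambda^2\delta\big).
\]
\end{theorem}

We will often use the entropy inequality
\begin{equation}\label{eq:gibbs}
\int Y\,d\mu\le\eta\Big(\cH(\mu\|\mu')+\log\int e^{Y/\eta}\,d\mu'\Big),\qquad\eta>0.
\end{equation}
We also apply it to conditional laws, given some of the positions and velocities. By the chain rule, the mean conditional relative entropy is at most $\cH(\mu\|\mu')$. We call this the conditional form of \eqref{eq:gibbs}.

\begin{corollary}[Navier--Stokes limit]\label{cor:main}
Let $\kappa=h(0)+|\nu-\nu_*|+\Lambda^2\delta$. For $t<T$, $k\le N$ and every measurable vector field $\varphi$ with $|\varphi|\le1$,
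\[
\int\Big|\frac1{N\ep}\sum_{i=1}^N\varphi(x_i)\cdot v_i-\int_{\T^d}\varphi\cdot u(t)\,dx\Big|^2d\brho_t\le C\Big(\kappa+\frac1{N\ep^2}\Big),
\]
and the $k$-particle marginal satisfies $\|\brho_t^{(N|k)}-M_t^{\otimes k}\|_{\mathrm{TV}}\le C\ep\sqrt{k\kappa}$.
\end{corollary}

\begin{proof}
Under $M_t^{\otimes N}$, the variable $Y$ inside the square is centered and sub-Gaussian, with variance proxy $C/(N\ep^2)$. Hence $\int e^{cN\ep^2Y^2}dM_t^{\otimes N}\le2$ for some $c>0$, and \eqref{eq:gibbs} gives the first bound. The second follows from $\cH(\brho_t^{(N|k)}\|M_t^{\otimes k})\le k\ep^2h(t)$, which is Han's inequality, and from Pinsker's inequality.
\end{proof}

\section{A Priori Estimates}\label{sec:apriori}

Constants $C,c>0$, and those implicit in $O(\cdot)$, depend only on $a,C_0,C_1$. The time variable is usually omitted. We write $\E$ for expectation under $\brho_t$, and
\[
\av{\varphi}=\E\,\varphi(z_1),\qquad[\psi]=\E\big[a_r(x_1-x_2)\psi(z_1,z_2)\big].
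\]
Bounds on functions of a pair are always understood on $\{|x-x_*|\le r\}$. We put $w=v-\ep u(x)$, and use $w_i$, $w_*$, $u_*$, $\varphi_*$ for values at $z_i$ or $z_*$. Let $R=R_0\sqrt\Lambda$, with $R_0\geq1$ so large that
\begin{equation}\label{eq:tail}
\int_{|v|>R/4}e^{|v|^2/4}\,d\gamma\le\ep^4 .
\end{equation}

\subsection{Entropy and dissipation}
The normalized dissipation is
\[
D(t)=\frac2{\ep^4}\int a_r(x_1-x_2)\big(\sqrt{f_t}-\sP_{12}\sqrt{f_t}\big)^2d\bga .
\]

\begin{lemma}\label{lem:basic}
For all $t<T$ we have $\int f_t^2\,d\bga\le e^{C_0N\ep^2}$, $h(t)\le C$, and
\begin{gather}
\cH_N(\brho_t\|\bga)+\ep^2\int_0^tD\,ds\le\cH_N(\brho_0\|\bga)\le C_0\ep^2,\label{eq:diss}\\
\Big|\av\varphi-\int\varphi\,d\gamma\Big|+\Big|\av\varphi-\int\varphi\,dM\Big|\le C\ep\qquad\text{if }|\varphi|\le1+|v|^2,\label{eq:one}\\
\av{|w|^2\one_{|w|>R/4}}\le4\ep^2(h+\ep^2).\label{eq:fast}
\end{gather}
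\end{lemma}

\begin{proof}
The $L^2$ bound and the first inequality in \eqref{eq:diss} are proved in the appendix. The second inequality follows from \ref{A2} and Jensen's inequality. By subadditivity, the first marginal has relative entropy at most $C_0\ep^2$ with respect to $\gamma$, and at most $\ep^2h$ with respect to $M$. Applying \eqref{eq:gibbs} to $\pm(\varphi-\int\varphi\,d\gamma)$ with $\eta=1/\ep$ bounds the first term in \eqref{eq:one}. The bound on the second follows, since $|\int\varphi\,d(M-\gamma)|\le C\ep$. Next,
\begin{equation}\label{eq:hid}
h=\ep^{-2}\cH_N(\brho_t\|\bga)-\av{\ep^{-1}u\cdot v-\tfrac12|u|^2},
\end{equation}
so $h\le C$ by \eqref{eq:diss} and \eqref{eq:one}. Finally, \eqref{eq:fast} follows from \eqref{eq:gibbs} with reference measure $M$ and $\eta=4$, together with \eqref{eq:tail}.
\end{proof}

We always have $\delta\ge\ep$ and $N\ep^2\ge n$. Since $h\le C$, Theorem \ref{thm:main} is trivial unless $\ep$ is small and $\Lambda^2\delta\le1$. We assume both from now on. Then
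\begin{equation}\label{eq:param}
n\ge\Lambda^6,\qquad r^{-d}\le\ep^{-4},\qquad\log N\le\log n+4\Lambda\le CN\ep^2\delta .
\end{equation}

\subsection{Cells of abnormal density}
Let $\ell$ be the power of $1/2$ with $r/(8\sqrt d)<\ell\le r/(4\sqrt d)$. Divide $\T^d$ into dyadic \emph{cells} of side $\ell$. Points of the same cell, or of two cells sharing a face, are at distance at most $r/2$.

Let $m=\lfloor N/2\rfloor$, and consider two groups of particles, $I=\{1,\dots,m\}$ and $J=\{m+1,\dots,2m\}$. The number $\bar n=m\ell^d$ is comparable to $n$. A cell is \emph{$I$-good} if the number of $I$-particles in it belongs to $[\bar n/2,2\bar n]$, and \emph{$I$-bad} otherwise. For $i\in I$, let $\chi_i$ be the indicator that $x_i$ lies in an $I$-good cell. Define $J$-good cells and $\chi_j$, $j\in J$, in the same way. Put
\[
B_I=\bar n\,\#\{I\text{-bad cells}\}+\sum_{i\in I}(1-\chi_i),\qquad B=B_I+B_J,\qquad F=\sum_{i=1}^N|v_i|^2\one_{|v_i|>R/2},
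\]
with $B_J$ defined like $B_I$. A ball of radius $r$ meets a bounded number of cells, and $a_r/m\le C/n$. So for every $x$,
\begin{equation}\label{eq:rows}
\frac1m\sum_{j\in J}\chi_j\,a_r(x-x_j)\le C,\qquad\frac1m\sum_{j\in J}a_r(x-x_j)\le C\Big(1+\frac Bn\Big),
\end{equation}
and the same holds for $I$.

We will use the following \emph{Poisson comparison}. The expectation of a nonnegative symmetric function of $m$ independent points with law $\mu$ is at most $e\sqrt m$ times its expectation under a Poisson process of intensity $m\mu$, the function being extended to all configurations in any nonnegative way. Indeed, the process has exactly $m$ points with probability at least $1/(e\sqrt m)$.

\begin{lemma}\label{lem:bad}
We have
\[
\E B+\E\sum_{i\in I}(1-\chi_i)|w_i|^2\le CN\ep^2(h+\delta),\qquad\E(B+F)^2\le C(N\ep^2)^2 .
\]
\end{lemma}

\begin{proof}
Let $\cN$ be Poisson with mean $\bar n$. It falls outside $[\bar n/2,2\bar n]$ with probability at most $2e^{-\bar n/8}$. By Cauchy--Schwarz, for small $c$ the expectation of $e^{c(\bar n+\cN)}$ on this event is at most $2e^{-c\bar n}$. There are at most $C\ep^{-4}$ cells, and $\bar n\ge c\Lambda^6$. Positions are independent and uniform under both $\bga$ and $M^{\otimes N}$, so the Poisson comparison gives
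\[
\int e^{cB_I}d\bga=\int e^{cB_I}dM^{\otimes N}\le C\sqrt N,
\]
and likewise for $B_J$. The bound on $\E B$ follows from \eqref{eq:gibbs} and \eqref{eq:param}.

Given the positions, the $w_i$ are independent standard Gaussian vectors under $M^{\otimes N}$. The conditional form of \eqref{eq:gibbs} with $\eta=4$ gives $\E\sum_I(1-\chi_i)|w_i|^2\le4N\ep^2h+C\,\E B$.

By \eqref{eq:tail}, $\int e^{F/4}d\bga\le e^{N\ep^4}$. Cauchy--Schwarz and the $L^2$ bound on $f_t$ now give $\E e^{cY}\le e^{CN\ep^2}$ for $Y=B_I,B_J,F$, with a smaller $c$. Since $N\ep^2\ge1$, the second moment bound follows.
\end{proof}

\subsection{Collision fluxes}
Let $\vartheta=\one\{|v|^2+|v_*|^2\le R^2\}$, a function that is invariant under collisions. By symmetry,
\[
[\psi]=\frac1{m^2}\,\E\sum_{i\in I,\,j\in J}a_r(x_i-x_j)\,\psi(z_i,z_j).
\]
We define the \emph{regular part} of this quantity by
\[
[\psi]^\circ=\frac1{m^2}\,\E\sum_{i\in I,\,j\in J}\chi_i\chi_j\,a_r(x_i-x_j)\,(\vartheta\psi)(z_i,z_j).
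\]
It does not change when the two arguments of $\psi$ are exchanged, and $[1]^\circ\le C$ by \eqref{eq:rows}.

\begin{lemma}\label{lem:flux}
Let $\psi$ be a locally bounded function on $\Pi^2$ with $\sP\psi=0$. Then
\begin{equation}\label{eq:flux}
\ep^{-2}\big|[\psi]^\circ\big|\le\sqrt{D\,[\psi^2+\sP(\psi^2)]^\circ}\le C\sqrt D\,\sup|\vartheta\psi| .
\end{equation}
If moreover $\psi^2\le R^2+|v|^2+|v_*|^2$, then
\begin{equation}\label{eq:irr}
\ep^{-2}\big|[\psi]-[\psi]^\circ\big|\le CR\,\delta\sqrt D .
\end{equation}
\end{lemma}

\begin{proof}
Fix a pair $(i,j)$. Let $(f,\psi)$ and $(f',\psi')$ be the values of these functions at two independent outcomes of its collision. Then $\sP_{ij}(f\psi)$ is the mean of
\[
\tfrac12(\sqrt f-\sqrt{f'})(\sqrt f+\sqrt{f'})(\psi-\psi').
\]
By Cauchy--Schwarz and $(\sqrt f+\sqrt{f'})^2\le2(f+f')$,
\[
|\sP_{ij}(f\psi)|^2\le2\,\sP_{ij}\big[(\sqrt f-\sP_{ij}\sqrt f)^2\big]\;\sP_{ij}\big[f(\psi^2+\sP(\psi^2))\big].
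\]
The weight $\chi_i\chi_j\vartheta a_r$ is invariant under the collision. Integrating against it, averaging over $(i,j)$ and using Cauchy--Schwarz again proves \eqref{eq:flux}.

For \eqref{eq:irr} we use the weight $(1-\chi_i\chi_j\vartheta)a_r$ instead. Note that
\[
(1-\chi_i\chi_j\vartheta)(R^2+|v_i|^2+|v_j|^2)\le\sum_{l\in\{i,j\}}\big(2R^2(1-\chi_l)+4|v_l|^2\one_{|v_l|>R/2}\big).
\]
By \eqref{eq:rows} and Lemma \ref{lem:bad}, the weighted mean of $\psi^2+\sP(\psi^2)$ is therefore at most
\[
\frac{CR^2}N\,\E\Big[(B+F)\Big(1+\frac Bn\Big)\Big]\le CR^2\big(\ep^2+\ep^4r^{-d}\big)\le CR^2\delta^2.\qedhere
\]
\end{proof}

\section{Proof of the Entropic Estimate (Theorem \ref{thm:main})}\label{sec:proof}

\subsection{Factorization of pair statistics}
We need two forms of molecular chaos, both proved in Section \ref{sec:fact}. The first is a law of large numbers.

\begin{lemma}\label{lem:rough}
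Let $\psi$ be a polynomial of degree at most $4$ in $(v,v_*)$, whose coefficients are measurable functions of $(x,x_*)$ bounded by $1$. Then
\[
\Big|[\psi]^\circ-\iint a_r(x-x_*)\,\psi\,d\gamma\,d\gamma\Big|\le C\Lambda^2\delta .
\]
\end{lemma}

The second has precision $o(\ep^2)$, up to a term that Gr\"onwall's inequality can absorb. For a function $\beta(x,z_*)$, set
\[
\bar\beta(x)=\int a_r(x-x_*)\,\beta(x,z_*)\,M(dz_*).
\]

\begin{lemma}[Second-order factorization]\label{lem:fine}
Let $q\ge1$ and $q_*\ge0$ be integers with $q+q_*\in\{2,3\}$. Let $\alpha$ be a polynomial on $\R^d$ of degree at most $q$, with coefficients bounded by $1$ and $\int\alpha(v)\,d\gamma=0$. Let $|\beta(x,z_*)|\le(1+|w_*|)^{q_*}$. Then
\[
\Big|[\alpha(w)\beta]^\circ-\av{\one_{|v|\le R}\,\alpha(w)\bar\beta}\Big|\le CR^{q+q_*-2}\,\ep^2\big(h+\Lambda\delta(1+\sqrt D)\big).
\]
When $q+q_*=2$, the indicator may be omitted.
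\end{lemma}

As a first consequence, the third-order Hermite moments are negligible. Let $\mathfrak H$ be the span of the polynomials
\[
H_{abc}(v)=v_av_bv_c-\one_{a=b}\,v_c-\one_{a=c}\,v_b-\one_{b=c}\,v_a,
\]
where the subscripts $a,b,c$ denote coordinates.

\begin{lemma}\label{lem:third}
If $\|\sigma\|_{C^2(\T^d)}\le1$ and $H=H_{abc}$, then
$|\av{\one_{|v|\le R}\,\sigma(x)H(v)}|\le CR^3\ep^2(1+\sqrt D)$.
\end{lemma}

\begin{proof}
For $G\in\mathfrak H$ let $\psi_G=(1-\sP)(G(v)+G(v_*))$. The operator $\sP$ is an average of orthogonal changes of the variables $(v,v_*)$, so it preserves the space of Hermite polynomials of order three. Hence
\[
\psi_G=(LG)(v)+(LG)(v_*)+\sum_l\alpha_l(v)\beta_l(v_*),
\]
where $L:\mathfrak H\to\mathfrak H$ is linear, and $\alpha_l,\beta_l$ are centered polynomials of degrees $(1,2)$ or $(2,1)$. We have $2\int G\,LG\,d\gamma=\iint\psi_G^2\,d\gamma\,d\gamma$. If $LG=0$, then $G$ is a collision invariant. It is thus a combination of $1$, $v$ and $|v|^2$ \cite[Section 3.1]{CIP}, and $G=0$. We may therefore choose $G$ with $LG=H$.

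Apply Lemma \ref{lem:fine} to each term of $\sigma(x)\psi_G(w,w_*)$, exchanging the two arguments in the second term. For the mixed terms $\bar\beta=0$. Since $a_r*\sigma=\sigma+O(r^2)$ and $h+\Lambda\delta\le C$, we get
\[
[\sigma(x)\psi_G(w,w_*)]^\circ=2\av{\one_{|v|\le R}\,\sigma H(w)}+O\big(R^3\ep^2(1+\sqrt D)\big).
\]
On $\{\vartheta=1\}$, the function $\psi_G(w,w_*)$ differs by $O(R^2\ep r)$ from $\psi_G(v-\ep u(x),v_*-\ep u(x))$, which is annihilated by $\sP$. By \eqref{eq:flux}, the left side is $O(R^3\ep^2(1+\sqrt D))$.

Finally, $H(v)=H(w)+\ep u\cdot\nabla H(w)+O(\ep^2(1+|w|))$. Since $\nabla H$ is a centered quadratic polynomial, the middle term contributes $O(\ep^2)$ by \eqref{eq:one} and \eqref{eq:fast}.
\end{proof}

\subsection{The integral inequality}
For two functions of time we write $X\simeq Y$ if, for all $t<T$,
\[
\Big|\int_0^t(X-Y)\,ds\Big|\le C\Lambda^2\delta+C\int_0^t\Theta\,h\,ds .
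\]
By \ref{A3} and \eqref{eq:diss}, $\int_0^T\Theta(1+\sqrt D)\,ds\le C$. So $X\simeq Y$ holds whenever
\[
|X-Y|\le C\Theta\big(h+\Lambda^2\delta(1+\sqrt D)\big).
\]
Each function to which we apply the preceding lemmas contains a derivative or an increment of $u$ or $p$. This supplies the factor $\Theta$.

Dynkin's formula and symmetry give, in time-integrated form,
\begin{equation}\label{eq:dynkin}
\frac d{dt}\av\varphi=\av{\partial_t\varphi+\ep^{-1}v\cdot\nabla_x\varphi}+\frac1{2\ep^2}\big[(\sP-1)(\varphi+\varphi_*)\big].
\end{equation}
We use this for $\varphi$ that are $C^1$ in $(t,x)$ and grow at most linearly in $v$, together with their derivatives. Conservation of energy makes all terms integrable.

Let $S=\frac12(\nabla u+\nabla u^{\mathsf T})$, which is traceless. Define
\[
\Psi_k=\tfrac12S(x):(v-v_*)^{\otimes2},\qquad\Psi_c=-\frac1{4\ep}(u-u_*)\cdot(v-v_*).
\]
Both functions are annihilated by $\sP$. Set
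\[
X_k=\ep^{-2}[\Psi_k]^\circ,\qquad X_c=\ep^{-2}[\Psi_c]^\circ,\qquad W=\ep^{-1}\av{v\cdot\Delta u},\qquad Z=\int_{\T^d}|\nabla u|^2dx .
\]
By \eqref{eq:one},
\begin{equation}\label{eq:W}
|W|+Z\le C\Theta,\qquad\ep^{-1}\av{w\cdot\Delta u}=W-\av{u\cdot\Delta u}\simeq W+Z .
\end{equation}

Take $\varphi=\ep^{-1}u\cdot v-\frac12|u|^2$ in \eqref{eq:dynkin}. Then $(\sP-1)(\varphi+\varphi_*)=2\Psi_c$, and \eqref{eq:NS} gives
\[
\partial_t\varphi+\ep^{-1}v\cdot\nabla_x\varphi=\ep^{-1}w\cdot(\nu\Delta u-\nabla p)+\ep^{-2}S:w^{\otimes2}.
\]
Combining this with \eqref{eq:hid} and \eqref{eq:diss}, we obtain
\begin{equation}\label{eq:balance}
h(t)\le h(0)-\int_0^t\Big(D+\frac\nu\ep\av{w\cdot\Delta u}-\frac1\ep\av{w\cdot\nabla p}+\frac1{\ep^2}\av{S:w^{\otimes2}}+\frac1{\ep^2}[\Psi_c]\Big)ds .
\end{equation}
By \eqref{eq:irr}, $\ep^{-2}[\Psi_c]\simeq X_c$. For the pressure, \eqref{eq:dynkin} with $\varphi=p$ reads
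\[
\ep^{-1}\av{w\cdot\nabla p}=\frac d{dt}\av p-\av{\partial_tp+u\cdot\nabla p}.
\]
The functions $p$, $\partial_tp$ and $u\cdot\nabla p$ have zero integral. Hence $\ep^{-1}\av{w\cdot\nabla p}\simeq0$ by \eqref{eq:one}.

\subsection{Identification of the stress}

\begin{proposition}\label{prop:stress}
We have $\ep^{-2}\av{S:w^{\otimes2}}\simeq X_k\simeq2W$ and $X_c\simeq\nu_cW$.
\end{proposition}

\begin{proof}
\emph{Step 1: the kinetic stress as a pair statistic.} Since $w-w_*=v-v_*-\ep(u-u_*)$,
\[
\Psi_k=\tfrac12S(x):(w-w_*)^{\otimes2}+\ep\,S(x):(u-u_*)\otimes(v-v_*)+O(\Theta\ep^4).
\]
The middle term is annihilated by $\sP$, so it contributes $O(\Theta R\ep^2\sqrt D)$ to $X_k$, by \eqref{eq:flux}. By symmetry, the regular part of the first term equals
\[
\big[\tfrac12(S(x)+S(x_*)):w^{\otimes2}\big]^\circ-\big[S(x):w\otimes w_*\big]^\circ .
\]
As $S$ is traceless, $w^{\otimes2}$ may be replaced by the centered matrix $w^{\otimes2}-\mathrm{Id}$. Lemma \ref{lem:fine} applies to the two terms with $(q,q_*)=(2,0)$ and $(1,1)$, and $\bar\beta=0$ for the second. Thus
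\[
X_k\simeq\ep^{-2}\av{\tfrac12(S+a_r*S):w^{\otimes2}}.
\]
The matrix $a_r*S-S$ is traceless and $O(\Theta r^2)$. By \eqref{eq:one}, its contribution is $O(\Theta\ep)$. This proves the first relation.

\emph{Step 2: the kinetic viscosity.} Take $\varphi=\one_{|v|\le R}\,S:v^{\otimes2}$ in \eqref{eq:dynkin}. Both $\varphi$ and $\partial_t\varphi$ are centered under $\gamma$, so $\av\varphi$ and $\av{\partial_t\varphi}$ are $O(\Theta\ep)$. The function $\psi=\frac12(\sP-1)(\varphi+\varphi_*)$ is bounded by $C\Theta R^2$. From
\[
v^{\otimes2}+v_*^{\otimes2}=\tfrac12(v+v_*)^{\otimes2}+\tfrac12(v-v_*)^{\otimes2}
\]
we see that $\psi+\frac12\Psi_k=O(\Theta rR^2)$ on $\{\vartheta=1\}$. Apply \eqref{eq:irr} to $\psi/(C\Theta R)$ and \eqref{eq:flux} to $\psi+\frac12\Psi_k$. This gives $\ep^{-2}[\psi]\simeq-\frac12X_k$, and therefore
\[
\tfrac12X_k\simeq\ep^{-1}\sum_{a,b,c}\av{\one_{|v|\le R}\,\partial_cS_{ab}\,v_av_bv_c}.
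\]
Since $S$ is traceless and $2\nabla\cdot S=\Delta u$,
\[
\sum_{a,b,c}\partial_cS_{ab}\,v_av_bv_c=v\cdot\Delta u+\sum_{a,b,c}\partial_cS_{ab}\,H_{abc}(v).
\]
The first term contributes $W+O(\Theta\ep)$, by \eqref{eq:fast}. The second contributes $O(\Theta R^3\ep(1+\sqrt D))$, by Lemma \ref{lem:third}. Hence $X_k\simeq2W$.

\emph{Step 3: the collisional viscosity.} Writing $v=w+\ep u$ and using symmetry,
\[
X_c=\frac1{2\ep^2}\Big[w\cdot\frac{u_*-u}\ep\Big]^\circ-\frac14\Big[\frac{|u-u_*|^2}{\ep^2}\Big]^\circ .
\]
Since $a$ is radial, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\frac{a_r*u-u}{2\ep^2}=\nu_c\Delta u+O(\Theta r^2),\qquad
\iint a_r(x-x_*)\frac{|u-u_*|^2}{4\ep^2}\,dx\,dx_*=\nu_cZ+O(\Theta r).
\end{equation}
Apply Lemma \ref{lem:fine} to the first term of $X_c$ and Lemma \ref{lem:rough} to the second. We find $X_c\simeq\nu_c\,\ep^{-1}\av{w\cdot\Delta u}-\nu_cZ$, and conclude by \eqref{eq:W}.
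\end{proof}

\subsection{Conclusion}
Let $\Psi=\Psi_k+\Psi_c$, $X=X_k+X_c$ and $V=[\Psi^2+\sP(\Psi^2)]^\circ$. By \eqref{eq:flux}, $|X|\le\sqrt{DV}$, so
\begin{equation}\label{eq:lower}
D\ge-2X-V .
\end{equation}
Under $\gamma\otimes\gamma$, the vector $v-v_*$ is centered Gaussian with covariance $2\,\mathrm{Id}$. For fixed positions, the mean of $\Psi^2$ is therefore $2|S|^2+|u-u_*|^2/(8\ep^2)$, and $\sP(\Psi^2)$ has the same mean. Both are polynomials of degree at most four in the velocities. Also $2\int|S|^2dx=Z$. Lemma \ref{lem:rough} and \eqref{eq:taylor} thus give
\[
V\simeq2Z+\nu_cZ=\nu_*Z .
\]
By Proposition \ref{prop:stress}, $X\simeq\nu_*W$.

In \eqref{eq:balance} we replace $\nu$ by $\nu_*$, at a cost of $C|\nu-\nu_*|$, and insert \eqref{eq:lower}. The resulting integrand is
\[
\simeq(-2X-V)+\nu_*(W+Z)+X\simeq0 .
\]
Consequently
\[
h(t)\le h(0)+C|\nu-\nu_*|+C\Lambda^2\delta+C\int_0^t\Theta\,h\,ds .
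\]
Since $h$ is bounded and $\int_0^T\Theta\,ds\le C_1$, Gr\"onwall's inequality proves Theorem \ref{thm:main}.\qed

\section{The Multiscale Estimate (Proof of Lemmas \ref{lem:rough} and \ref{lem:fine})}\label{sec:fact}

Time is fixed throughout this section. Given $\beta(x,z_*)$, define the fluctuation field
\[
g(x)=\frac1m\sum_{j\in J}\chi_j\,a_r(x-x_j)\,\beta(x,z_j)-\bar\beta(x).
\]
It depends only on the $J$-particles. For any numbers $(\alpha_i)_{i\in I}$,
\begin{equation}\label{eq:split}
\frac1{m^2}\sum_{i\in I,\,j\in J}\chi_i\chi_j\,a_r(x_i-x_j)\,\alpha_i\,\beta(x_i,z_j)=\frac1m\sum_{i\in I}\chi_i\,\alpha_i\,\big(\bar\beta(x_i)+g(x_i)\big).
\end{equation}

\subsection{Concentration of the fluctuation field}
If $Q$ is a union of cells, $|Q|$ denotes their number.

\begin{lemma}\label{lem:conc}
Assume $|\beta|\le1+|w_*|$. Let $\cQ$ be a family of disjoint unions of cells. For $Q\in\cQ$, let $\pi_Q$ be a probability measure on $Q$ that gives mass at most $4/|Q|$ to each cell. These objects may depend on $(x_i)_{i\in I}$. Then
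\begin{equation}\label{eq:conc}
\E\sum_{Q\in\cQ}\bar n|Q|\Big(\int g\,d\pi_Q\Big)^2\le CN\ep^2(h+\delta)+C\,\E\,\#\cQ .
\end{equation}
In particular,
\begin{equation}\label{eq:g2}
\E\sum_{i\in I}\chi_i\,g(x_i)^2\le CN(\ep^2+n^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Fix $(x_i)_{i\in I}$, and first let the $J$-particles form a Poisson process of intensity $mM$, with expectation $\mathbf E$. For $s\in\R^{\cQ}$,
\[
\sum_Qs_Q\sqrt{\bar n|Q|}\int g\,d\pi_Q=\sum_A\Sigma_A,\qquad
\Sigma_A=\chi_A\sum_{x_j\in A}\xi(z_j)-m\int_{A\times\R^d}\xi\,dM .
\]
Here $A$ runs over the cells, $\chi_A$ is the indicator that $A$ is $J$-good, and
\[
\xi(z_*)=\frac1m\sum_Qs_Q\sqrt{\bar n|Q|}\int a_r(x-x_*)\,\beta(x,z_*)\,\pi_Q(dx).
\]
Assign the number $|s_Q|\,|Q|^{-1/2}$ to each cell of $Q$. Let $\lambda_A$ be the sum of these numbers over the cells within distance $r$ of $A$. Then
\[
|\xi(z_*)|\le C\lambda_A\,\bar n^{-1/2}(1+|w_*|)\quad\text{for }x_*\in A,\qquad\sum_A\lambda_A^2\le C|s|^2 .
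\]

The variables $\Sigma_A$ are independent. Let $\cN$ be the number of points in $A$, and let $\xi_A$ be the mean of $\xi$ under $M$ conditioned on $x_*\in A$. Then
\[
\Sigma_A=\chi_A\sum_{x_j\in A}(\xi(z_j)-\xi_A)+(\chi_A\cN-\bar n)\,\xi_A .
\]
Given $\cN$, the first term is a sum of at most $2\bar n$ independent centered sub-Gaussian variables. Also $|\chi_A\cN-\bar n|\le2\min(|\cN-\bar n|,\bar n)$, which has sub-Gaussian norm $O(\sqrt{\bar n})$ by Bernstein's inequality. So $\Sigma_A$ has sub-Gaussian norm $O(\lambda_A)$, and
\[
\mathbf E\exp\Big(\sum_Qs_Q\sqrt{\bar n|Q|}\int(g-\mathbf Eg)\,d\pi_Q\Big)\le e^{C|s|^2}.
\]
Integrating in $s$ against a centered Gaussian with small variance yields
\[
\mathbf E\exp\Big(c\sum_Q\bar n|Q|\Big(\int(g-\mathbf Eg)\,d\pi_Q\Big)^2\Big)\le2^{\#\cQ}.
\]
The mean $\mathbf Eg$ is due only to the factors $\chi_j$, and $|\mathbf Eg|\le Ce^{-c\bar n}\le\ep^2$. Now apply the Poisson comparison, and then the conditional form of \eqref{eq:gibbs} given $(x_i)_{i\in I}$. The left side of \eqref{eq:conc} is at most
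\[
C\big(N\ep^2h+\log N+\E\,\#\cQ+N\ep^4\big),
\]
and \eqref{eq:param} gives \eqref{eq:conc}.

For \eqref{eq:g2}, let $\cQ$ consist of the $I$-good cells, of which there are at most $CN/n$. Let $\pi_Q$ be the point mass at an $I$-particle chosen uniformly in $Q$, and average over these choices.
\end{proof}

\subsection{Exchanging distant velocities}
A \emph{cube of level $k$} is a dyadic cube of side $2^k\ell\le1$. It is \emph{good} if all its cells are $I$-good. Let $\cQ_k$ be the family of good cubes of level $k$, and put $I_Q=\{i\in I:x_i\in Q\}$. Let $\tau_{ij}$ exchange $v_i$ and $v_j$, leaving all positions fixed. Define a function of the positions by
\[
\cE_{ij}=\int\big(\sqrt{f\circ\tau_{ij}}-\sqrt f\big)^2,
\]
where the integral is over all velocities, with respect to the standard Gaussian measure. The next lemma is a version of the classical moving particle lemma \cite{KL}.

\begin{lemma}\label{lem:swap}
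For every level $k$,
\[
\int_{(\T^d)^N}\sum_{Q\in\cQ_k}\frac1{\#I_Q}\sum_{i,j\in I_Q}\cE_{ij}\,d\boldsymbol x\le C4^kN\ep^4D .
\]
\end{lemma}

\begin{proof}
Fix the positions and $Q\in\cQ_k$. If $i=i_0,i_1,\dots,i_b=j$ are distinct indices, then $\tau_{ij}$ is a product of the exchanges $\tau_{i_{s-1}i_s}$, each used at most twice. These maps preserve the Gaussian measure, so
\[
\cE_{ij}\le4b\sum_{s=1}^b\cE_{i_{s-1}i_s}.
\]
Join any two distinct cells of $Q$ by the path that corrects one coordinate after another. It has at most $d2^k$ steps, and each pair of neighboring cells is used by at most $C2^{k(d+1)}$ paths. Choose one $I$-particle uniformly in each cell of a path, and average the last inequality. Every cell of $Q$ contains between $\bar n/2$ and $2\bar n$ such particles. We obtain
\[
\frac1{\#I_Q}\sum_{i,j\in I_Q}\cE_{ij}\le\frac{C\,2^k\,2^{k(d+1)}}{2^{kd}\,\bar n}\sum_{\substack{i,j\in I_Q\\|x_i-x_j|\le r/2}}\cE_{ij}\le\frac{C4^k}N\sum_{i,j\in I_Q}a_r(x_i-x_j)\,\cE_{ij},
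\]
using \ref{A1} in the last step. Since $\sP_{ij}\sqrt f$ is invariant under $\tau_{ij}$, we have $\cE_{ij}\le4\int(\sqrt f-\sP_{ij}\sqrt f)^2$. It remains to sum over $Q$, integrate over the positions, and use the symmetry of $f$.
\end{proof}

\subsection{The second-order estimate}

\begin{proposition}\label{prop:multi}
Let $\alpha:\R^d\to\R$ be Lipschitz, with $\int\alpha(v)\,d\gamma=0$ and $|\alpha|+|\nabla\alpha|\le R^2$. Assume one of the following:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\alpha(w)|\le1+|w|$ and $|\beta|\le1+|w_*|$;
\item $|\alpha(w)|\le1+|w|^2$ and $|\beta|\le1$.
\end{enumerate}
Then
\[
\Big|\E\sum_{i\in I}\chi_i\,\alpha(w_i)\,g(x_i)\Big|\le CN\ep^2\big(h+\Lambda\delta(1+\sqrt D)\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: decomposition.} Let $K\ge0$ be the integer with $2^K\ep\le\delta<2^{K+1}\ep$. Then $K\le C\Lambda$ and $2^K\ell\le1$. Let $\cQ_*$ be the family of cubes that are maximal among the good cubes of level at most $K$. They partition the union of the $I$-good cells.

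Write $\alpha_i=\alpha(w_i)$, and let $g_Q$ be the average of $g(x_i)$ over $i\in I_Q$. For $Q\in\cQ_k$ and $i\in I_Q$, define $g_{i,k}$ as follows. If $k=0$, it is $g(x_i)$. If $k\ge1$, it is $g_{Q'}$, where $Q'$ is the cube of level $k-1$ containing $x_i$. In both cases the average of $g_{i,k}$ over $I_Q$ is $g_Q$. By telescoping,
\[
\sum_{i\in I}\chi_i\,\alpha_i\,g(x_i)=T_*+\sum_{k=0}^KT_k,\qquad T_*=\sum_{Q\in\cQ_*}\sum_{i\in I_Q}\alpha_i\,g_Q,
\]
where
\[
T_k=\sum_{Q\in\cQ_k}\sum_{i\in I_Q}\alpha_i(g_{i,k}-g_Q)=\sum_{Q\in\cQ_k}\frac1{\#I_Q}\sum_{i,j\in I_Q}(\alpha_i-\alpha_j)\,g_{i,k}.
\]
For a good cube $Q$ we have $\#I_Q\le2\bar n|Q|$, and the empirical measure of $(x_i)_{i\in I_Q}$ is an admissible choice of $\pi_Q$ in Lemma \ref{lem:conc}.

\emph{Step 2: the stopped cubes.} Since $d\ge2$ and $n^{-1}\le\delta^3$, the number of cubes of level $K$ is at most
\[
\frac{CN}{n\,4^{K}}\le\frac{CN\ep^2}{n\delta^2}\le CN\ep^2\delta .
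\]
A cube of $\cQ_*$ of lower level is one of the $2^d$ children of a cube containing an $I$-bad cell. There are at most $2^dKB/\bar n\le CB$ such cubes. By Lemma \ref{lem:bad}, $\E\,\#\cQ_*\le CN\ep^2(h+\delta)$. Lemma \ref{lem:conc} then gives
\[
\E\sum_{Q\in\cQ_*}\#I_Q\,g_Q^2\le CN\ep^2(h+\delta).
\]
Condition on all positions and on the velocities of the $J$-particles. This fixes $\cQ_*$ and the $g_Q$, while under $M^{\otimes N}$ the variables $\alpha_i$, $i\in I$, are independent and centered. In case (i), $\log\int e^{s\alpha}d\gamma\le Cs^2$ for all $s$. In case (ii) this holds for $|s|\le c$, and $|g|\le C$ by \eqref{eq:rows}. In both cases, the conditional form of \eqref{eq:gibbs} with a large constant $\eta$ yields
\[
|\E T_*|\le CN\ep^2h+C\,\E\sum_{Q\in\cQ_*}\#I_Q\,g_Q^2\le CN\ep^2(h+\delta).
\]

\emph{Step 3: the intermediate scales.} Use \eqref{eq:g2} for $k=0$, and \eqref{eq:conc} with $\cQ=\cQ_{k-1}$ for $k\ge1$. Since $h\le C$ and $d\ge2$,
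\[
G_k:=\E\sum_{Q\in\cQ_k}\sum_{i\in I_Q}g_{i,k}^2\le CN\big(\ep^2+4^{-k}n^{-1}\big).
\]
For $i,j\in I_Q$ with $Q\in\cQ_k$, we have $|x_i-x_j|\le2^k\ep$. Hence
\[
\alpha_i-\alpha_j=\phi_{ij}+O(R^22^k\ep^2),\qquad\phi_{ij}=\alpha(v_i-\ep u(x_i))-\alpha(v_j-\ep u(x_i)).
\]
The error term contributes at most $CR^22^k\ep^2\sqrt{NG_k}$ to $|\E T_k|$.

The function $\phi_{ij}$ is odd under $\tau_{ij}$, while $g_{i,k}$ does not depend on the velocities of the $I$-particles. Integrating over the velocities at fixed positions, we get
\[
\Big|\int f\,\phi_{ij}\,g_{i,k}\Big|=\frac12\Big|\int(f-f\circ\tau_{ij})\,\phi_{ij}\,g_{i,k}\Big|\le2R^2\,\cE_{ij}^{1/2}\Big(\int f\,g_{i,k}^2\Big)^{1/2}.
\]
By Cauchy--Schwarz and Lemma \ref{lem:swap}, these terms contribute at most $CR^2(4^kN\ep^4D\,G_k)^{1/2}$. Altogether,
\[
|\E T_k|\le CR^2N\ep^2(1+\sqrt D)\big(2^k\ep+n^{-1/2}\big).
\]
Finally, $\sum_{k\le K}(2^k\ep+n^{-1/2})\le2\delta+C\Lambda n^{-1/2}\le C\delta$ by \eqref{eq:param}, and $R^2\le C\Lambda$.
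\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fine}]
Let $\phi:[0,\infty)\to[0,1]$ be a fixed Lipschitz function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\alpha'$ be $\alpha(w)\phi(|w|/R)$ minus its Gaussian mean. This mean is $O(\ep^4)$ by \eqref{eq:tail}. Let $\beta'=\beta\one_{|w_*|\le R}$. Then
\[
|\vartheta\,\alpha(w)\beta-\alpha'(w)\beta'|\le CR^{q+q_*}\big(\one_{|w|>R/4}+\one_{|w_*|>R/4}+\ep^4\big).
\]
By \eqref{eq:rows} and \eqref{eq:fast}, we may replace $\vartheta\alpha\beta$ by $\alpha'\beta'$ in the definition of $[\alpha\beta]^\circ$, with an error
\begin{equation}\label{eq:cuterr}
O\big(R^{q+q_*-2}\ep^2(h+\delta)\big).
\end{equation}

Now use \eqref{eq:split} with $\alpha'$ and $\beta'$. Up to constant factors, Proposition \ref{prop:multi} applies to the following pairs:
\begin{itemize}
\item $(\alpha',\beta')$, if $(q,q_*)$ is $(1,1)$ or $(2,0)$;
\item $(\alpha'/R,\beta')$, if $(q,q_*)$ is $(2,1)$ or $(3,0)$;
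\item $(\alpha',\beta'/R)$, if $(q,q_*)=(1,2)$.
\end{itemize}
So the term containing $g$ satisfies the asserted bound.

The remaining term is $m^{-1}\E\sum_I\chi_i\,\alpha'(w_i)\,\overline{\beta'}(x_i)$. Here $|\overline{\beta'}|\le C$ and $|\alpha'(w)|\le CR^{q+q_*-2}(1+|w|^2)$. By Lemma \ref{lem:bad}, removing the factors $\chi_i$ produces an error \eqref{eq:cuterr}. Moreover,
\[
\big|\alpha'(w)\overline{\beta'}-\one_{|v|\le R}\,\alpha(w)\bar\beta\big|\le CR^q\big(\one_{|w|>R/4}+\ep^4\big),
\]
and \eqref{eq:fast} bounds the mean of this difference by \eqref{eq:cuterr} as well. The last assertion of the lemma also follows from \eqref{eq:fast}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rough}]
It suffices to treat $\psi=\sigma(x,x_*)\,v^\mu v_*^{\mu'}$, with $|\sigma|\le1$ and multi-indices satisfying $|\mu|+|\mu'|\le4$. Let $\alpha=v^\mu\one_{|v|\le R}$ and $\beta=\sigma v_*^{\mu'}\one_{|v_*|\le R}$. By \eqref{eq:rows} and \eqref{eq:fast}, replacing $\vartheta\psi$ by $\alpha\beta$ costs $O(R^4\ep^2)$. In \eqref{eq:split}, the term containing $g$ has mean $O(R^4(\ep+n^{-1/2}))$, by \eqref{eq:g2} applied to $\beta/R^{|\mu'|}$. By Lemma \ref{lem:bad} and \eqref{eq:one}, the other term has mean $\int\alpha\bar\beta\,d\gamma+O(R^4\ep)$. Replacing $M$ by $\gamma$ in $\bar\beta$ and removing the cutoffs costs $O(R^4\ep)$. All these errors are $O(\Lambda^2\delta)$.
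\end{proof}

\section{Some Special Cases}\label{sec:cases}

In this section $\brho_0=M_0^{\otimes N}$, so that $h(0)=0$.

\subsection{Interaction range equal to the mean free path}
Let $r=\ep$ and $\nu=2+m_2/(4d)$. Theorem \ref{thm:main} gives
\[
\sup_{t<T}h(t)\le C\log^2(1/\ep)\,\big((N\ep^d)^{-1/3}+\ep^{2-d/2}\big).
\]
By Corollary \ref{cor:main}, the empirical velocity field converges to $u$ whenever $\ep\to0$ and $N\ep^d/\log^6(1/\ep)\to\infty$. In dimension three, the mean free path may thus be any $\ep\to0$ with $\ep\gg N^{-1/3}\log^2N$.

At time zero, each coordinate of $(N\ep)^{-1}\sum_iv_i$ is, given the positions, Gaussian with variance $1/(N\ep^2)$. A deterministic limit therefore requires $N\ep^2\to\infty$. In dimension two our condition is optimal up to the logarithmic factor.

\subsection{The Boltzmann regime}
Let $\ep=N^{-s}$ with $0<s<1/d$, and let $r=\ep^b$ with $1<b<\min(4,1/s)/d$. Then $r/\ep\to0$, and both $\delta$ and $\nu_c$ decay like powers of $N$. With $\nu=2$ we obtain
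\[
\sup_{t<T}h(t)\le CN^{-c},
\]
where $c$ and $C$ now also depend on $s$ and $b$. The value $2$ is the Chapman--Enskog viscosity of the Boltzmann equation with this collision rule.

\subsection{Estimates for all times}
If $u(0)$ is smooth and has zero mean, the solution of \eqref{eq:NS} is global when $d=2$, and also when $d=3$ and $u(0)$ is small in $H^1$. In these cases it decays exponentially together with all its derivatives \cite{Temam,FS}. Hence \ref{A3} holds with $T=\infty$, and the estimates of this section are uniform over $t\in[0,\infty)$.

\appendix
\section{Entropy Dissipation}

Let $\mathcal A$ be the jump part of \eqref{eq:gen}. It is bounded, self-adjoint and nonpositive on $L^2(\bga)$. Let $\Phi_t$ be the free flow, which preserves $\bga$. The curve $f_t\circ\Phi_t$ solves a linear differential equation in $L^2(\bga)$ whose coefficient is bounded and strongly continuous. It is therefore continuously differentiable, with derivative $(\mathcal Af_t)\circ\Phi_t$. In particular $\int f_t^2\,d\bga$ is nonincreasing.

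For $s>0$, the function $y\mapsto(y+s)\log(y+s)$ has a bounded second derivative on $[0,\infty)$. With $\phi=f_t+s$, the chain rule gives
\[
\frac d{dt}\int\phi\log\phi\,d\bga=-\frac N{2\ep^2}\int a_r(x_1-x_2)(\phi-\sP_{12}\phi)\log\phi\,d\bga .
\]
Apply the inequality $(y-y')(\log y-\log y')\ge4(\sqrt y-\sqrt{y'})^2$ to the values of $\phi$ at two independent outcomes of the collision. This yields
\[
\sP_{12}\big[(\phi-\sP_{12}\phi)\log\phi\big]\ge4\,\sP_{12}\big[(\sqrt\phi-\sP_{12}\sqrt\phi)^2\big].
\]
Integrating in time and letting $s\to0$ proves the first inequality in \eqref{eq:diss}.

\begin{thebibliography}{99}
\bibitem{AL} M. Arnese and D. Lacker. Sharp propagation of chaos for mean field Langevin dynamics, control, and games. arXiv:2603.10988.
\bibitem{BGL} C. Bardos, F. Golse, and C. D. Levermore. Fluid dynamic limits of kinetic equations II. \emph{Comm. Pure Appl. Math.} 46, 1993.
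\bibitem{BL} J. Beltr\'an and C. Landim. A lattice gas model for the incompressible Navier--Stokes equation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44, 2008.
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, and S. Simonella. Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma). arXiv:2602.04407.
\bibitem{CIP} C. Cercignani, R. Illner, and M. Pulvirenti. \emph{The Mathematical Theory of Dilute Gases}. Springer, 1994.
\bibitem{DEL} A. De Masi, R. Esposito, and J. L. Lebowitz. Incompressible Navier--Stokes and Euler limits of the Boltzmann equation. \emph{Comm. Pure Appl. Math.} 42, 1989.
\bibitem{DHM} Y. Deng, Z. Hani, and X. Ma. Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory. arXiv:2503.01800.
\bibitem{EMY} R. Esposito, R. Marra, and H.-T. Yau. Navier--Stokes equations for stochastic particle systems on the lattice. \emph{Comm. Math. Phys.} 182, 1996.
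\bibitem{FS} C. Foias and J.-C. Saut. Asymptotic behavior, as $t\to+\infty$, of solutions of Navier--Stokes equations and nonlinear spectral manifolds. \emph{Indiana Univ. Math. J.} 33, 1984.
\bibitem{GSR} F. Golse and L. Saint-Raymond. The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels. \emph{Invent. Math.} 155, 2004.
\bibitem{GJ} P. Gon\c calves and M. Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. \emph{Arch. Ration. Mech. Anal.} 212, 2014.
\bibitem{GM} C. Graham and S. M\'el\'eard. Stochastic particle approximations for generalized Boltzmann models and convergence estimates. \emph{Ann. Probab.} 25, 1997.
\bibitem{JW} P.-E. Jabin and Z. Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.} 214, 2018.
\bibitem{JM} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
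\bibitem{Kac} M. Kac. Foundations of kinetic theory. \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}, vol. III, 1956.
\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem{LP} M. Lachowicz and M. Pulvirenti. A stochastic system of particles modelling the Euler equation. \emph{Arch. Ration. Mech. Anal.} 109, 1990.
\bibitem{Lacker} D. Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. \emph{Probab. Math. Phys.} 4, 2023.
\bibitem{LLN} T. S. Lim, Y. Lu, and J. Nolen. Quantitative propagation of chaos in a bimolecular chemical reaction-diffusion model. \emph{SIAM J. Math. Anal.} 52, 2020.
\bibitem{LZ} T. S. Lim and S. Zhang. Entropic chaos of mixed mean-field jump processes. arXiv preprint, November 2025.
\bibitem{OVY} S. Olla, S. R. S. Varadhan, and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155, 1993.
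\bibitem{PS} M. Pulvirenti and S. Simonella. Some considerations on the fluid-dynamical limit of particle systems. arXiv:2609.18550.
\bibitem{QY} J. Quastel and H.-T. Yau. Lattice gases, large deviations, and the incompressible Navier--Stokes equations. \emph{Ann. of Math.} 148, 1998.
\bibitem{SR} L. Saint-Raymond. \emph{Hydrodynamic Limits of the Boltzmann Equation}. Lecture Notes in Math. 1971, Springer, 2009.
\bibitem{Temam} R. Temam. \emph{Navier--Stokes Equations and Nonlinear Functional Analysis}, 2nd ed. SIAM, 1995.
\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22, 1991.
\end{thebibliography}
\end{document}
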